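\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,theorem}
\numberwithin{equation}{section}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
{\theorembodyfont{\rmfamily}\newtheorem{rmk}[thm]{Remark}}

\newcommand{\qed}{\hfill \mbox{\raggedright \rule{.07in}{.1in}}}
\newenvironment{proof}{\vspace{1ex}\noindent{\bf Proof}\hspace{0.5em}}{\hfill\qed\vspace{1ex}}
\newenvironment{pfof}[1]{\vspace{1ex}\noindent{\bf Proof of #1}\hspace{0.5em}}{\hfill\qed\vspace{1ex}}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Id}{\operatorname{Id}}
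\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}

\title{Steady icosahedral quasicrystals in the Swift-Hohenberg equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Swift-Hohenberg equation in $\R^3$ has steady-state quasicrystals with icosahedral symmetry for every sufficiently small positive value of the bifurcation parameter. The solutions are smooth and quasiperiodic with six independent frequencies, and they exist for a set of wavenumbers of positive measure. The existence theorems previously available for steady quasipatterns in this equation are planar and omit some values of the parameter.

The symmetry fixes the frequencies up to scale, so the small divisors cannot be handled by choosing the frequencies generically. Instead, we show that the resonant surface of the linearised equation is transcendental and count resonances by the determinant method of Bombieri and Pila.
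\end{abstract}

\tableofcontents

\section{Introduction}

The first quasicrystal to be identified, an alloy of aluminium and manganese, had icosahedral symmetry~\cite{SBGC}. It was soon proposed that such a structure is a critical point of a Landau free energy~\cite{Bak}, and icosahedral equilibria have since been computed numerically in phase field models~\cite{SAKR}. The simplest partial differential equation (PDE) of this kind is the Swift-Hohenberg equation~\cite{SwiftHoh}
\begin{equation}\label{eq:SH}
\partial_tu=-(\Delta+1)^2u+\lambda u-u^3 .
\end{equation}

Melbourne, Rademacher, Rink and Zelik~\cite{MRRZ1,MRRZ2} call a function $u(x)=\sum a_ke^{ik\cdot x}$ a \emph{quasicrystal} if
\begin{itemize}
\item[(i)] the wavevectors $k$ lie in a finitely-generated, relatively dense group, and $\sum|a_k|<\infty$;
\item[(ii)] the wavevectors whose amplitudes exceed some positive threshold generate a group that is not uniformly discrete.
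\end{itemize}
They construct global solutions of~\eqref{eq:SH} of this type with icosahedral and other non-crystallographic symmetries. Those solutions evolve in time, and $\sum|a_k|$ is not known to stay bounded. The existence of steady states is left open in~\cite{MRRZ1,MRRZ2}.

Steady states lead to a small divisor problem. In the plane, the formal series was studied in~\cite{RR} and was shown in~\cite{IR10} to solve the equation up to an exponentially small error. Braaksma, Iooss and Stolovitch~\cite{BIS} then obtained exact planar quasipatterns for a Cantor set of values of $\lambda$ of asymptotically full measure. This is the closest earlier result. It has been extended to convection~\cite{BI} and to superposed hexagons~\cite{Iooss,IR22}, but all of these solutions are quasiperiodic in two directions only. We are not aware of a published existence proof in the icosahedral case.

Here, we prove that~\eqref{eq:SH} has steady icosahedral quasicrystals in $\R^3$ for \emph{every} small $\lambda>0$, see Theorem~\ref{thm:main}.

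The linearisation about such a solution is indefinite, and its small divisors accumulate on a surface in the space of wavevectors. Our framework is the Newton scheme of Craig, Wayne and Bourgain~\cite{CW,Bourgain}, with the multiscale analysis of Bourgain, Goldstein and Schlag~\cite{BGS} based on Cartan's estimate and semialgebraic sets. This requires that a box of size $N$ in the frequency lattice contains at most $N^{1-c}$ resonant sites. In higher dimensions, such bounds are usually obtained by discarding frequencies~\cite{Bourgain07,JLS,KPS}. Generic frequencies are used likewise for the spatially quasiperiodic standing waves in~\cite{Wang}. Icosahedral symmetry leaves no such freedom. We use instead that the frequencies are algebraic. The method of Bombieri and Pila~\cite{BP}, in the form used by Pila and Wilkie~\cite{PW}, gives the required bound provided the resonant surface contains no segment and no piece of an algebraic surface of bounded degree. We verify this near onset and show that it passes from each scale to the next. A second family of small divisors, the \emph{phasons}, is forced by symmetry and is treated separately.

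The paper is organised as follows. Section~\ref{sec:qc} contains the main result and the approximate solutions. Section~\ref{sec:count} is devoted to counting lattice points. In Section~\ref{sec:lin}, we estimate the set of resonant wavevectors, and in Section~\ref{sec:ph} we deal with the phasons. The steady states are constructed in Section~\ref{sec:exist}. The standard results that we quote are stated in Appendix~\ref{app}.

\section{Icosahedral quasicrystals}\label{sec:qc}

We state the main result in Subsection~\ref{sec:main} and pass to the Fourier amplitudes in Subsection~\ref{sec:approx}.

\subsection{Statement of the main result}\label{sec:main}

Let $\tau=(1+\sqrt5)/2$ and let $k_1,\dots,k_6$ be the vectors $(0,\pm1,\tau)$, $(\pm1,\tau,0)$, $(\tau,0,\pm1)$. The points $\pm k_j$ are the vertices of an icosahedron, with $|k_j|^2=R:=2+\tau$ and $k_i\cdot k_j=\pm R/\sqrt5$ for $i\neq j$. Let $H$ be its symmetry group, of order $120$. For $m\in\Z^6$ set $Am=\sum m_jk_j$. Then $H$ acts on $\Z^6$ by signed permutations and is transitive on $S=\{\pm e_1,\dots,\pm e_6\}$.

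We write $|m|$ for the Euclidean norm, $|m|_1=\sum|m_j|$ and $\Lambda_N=\{m\in\Z^6:|m|\le N\}$. For sequences on $\Z^6$, the norms
\[
\|f\|_{(s)}=\sum_m|f_m|\exp(s|m|^{0.95})
\]
are submultiplicative for convolution, which we write as a product. The indicator functions of $\{m\}$ and $S$ are denoted $\delta_m$ and $\one_S$.

\begin{thm}\label{thm:main}
There exist $\lambda_0,C>0$ and, for every $\lambda\in(0,\lambda_0)$, a set $E_\lambda\subset(0,\frac1{10})$ of positive measure with the following property. For $\eta\in E_\lambda$ and $\kappa=(1-\eta\sqrt\lambda)^{-1/2}$, equation~\eqref{eq:SH} on $\R^3$ has a steady-state solution
\begin{equation}\label{eq:u}
u(x)=\sqrt{\lambda-(\kappa^2-1)^2}\,\sum_{m\in\Z^6}U_m\,e^{i\kappa Am\cdot x/\sqrt R},
\end{equation}
where $U$ is real and $H$-invariant and $\|U-33^{-1/2}\one_S\|_{(1)}\le C\lambda$. Moreover, the measure of $E_\lambda$ tends to $\frac1{10}$ as $\lambda\to0$.
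\end{thm}

The twelve leading wavevectors have length $\kappa$ and generate a group of rank six, so $u$ satisfies conditions~(i) and~(ii). Its hull function on the six-torus is of Gevrey class.

\begin{rmk}
It follows that the global attractor studied in~\cite{MRRZ2} contains uncountably many non-congruent icosahedral equilibria for each small $\lambda>0$. For these solutions, both $\sum|a_k|$ and the distance from the spatially constant functions are comparable to $\sqrt\lambda$ for all time. We make no claim about stability, nor about the further density condition on the Fourier support called~(iii) in~\cite{MRRZ1,MRRZ2}.
\end{rmk}

\subsection{Approximate solutions and linearisation}\label{sec:approx}

Set $\xi(k)=k\cdot k/R-1$ for $k\in\C^3$, and let $*$ denote the conjugation $\sqrt5\mapsto-\sqrt5$. We use repeatedly that $|xx^*|\ge1$ for nonzero $x\in\Z[\tau]$. Since $|Am|^2/R\in|m|^2+\Z/\sqrt5$,
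\begin{equation}\label{eq:gal}
|Am|^2/R+|(Am)^*|^2/R^*=2|m|^2,\qquad R^*>0 .
\end{equation}
Also, $\xi(Am)=0$ only for $m\in S$. Hence
\begin{equation}\label{eq:dio}
|Am|\ge c|m|^{-1}\ \ (m\neq0),\qquad |\xi(Am)|\ge c(1+|m|)^{-2}\ \ (m\notin S).
\end{equation}

Let $\eps=\sqrt\lambda$, $\mu=(1-\eps\eta)^2-\eta^2$ and $p=\xi^2+2\eps\eta\xi$. Substitution shows that~\eqref{eq:u} is a steady state if and only if $\cF(U)=0$, where
\[
\cF(U)_m=p(Am)U_m+\eps^2\mu(U^3-U)_m .
\]

The constants are chosen in the following order: a degree $r$ (Section~\ref{sec:count}); an exponent $\theta\le10^{-4}$ depending only on $r$ (Subsection~\ref{sec:LDT}); a compact interval $I\subset(0,\frac1{10})$ of length at most $\frac1{100}$, an integer $\nu\ge2$ and an exponent $c_1$ (Lemma~\ref{lem:base}); and a sufficiently small $c_0\le\frac1{200}$. Constants $c,C>0$ may depend on these, and $\eps$ is sufficiently small throughout. Set
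\[
L_0=\eps^{-c_0},\qquad N_0=(L_0/3)^\theta,\qquad n_0=N_0^{0.02}.
\]
Each of these is a power of $1/\eps$ up to a constant, so $\exp(n_0^c)$ exceeds every fixed power of $1/\eps$. A superscript $[\nu]$ denotes truncation of a power series after the term in $\eps^\nu$.

\begin{prop}\label{prop:approx}
(a) The equation $\cF(U)=0$ has an invariant formal solution $U^{\rm f}=33^{-1/2}\one_S+O(\eps^2)$ whose coefficients are finitely supported and holomorphic in $|\eta|<\frac15$. If $|m|_1$ is even, then $U^{\rm f}_m=0$. If $|m|_1=2i+1$, then $U^{\rm f}_m=(-1)^ic_m\eps^{2i}+O(\eps^{2i+1})$, where $c_m>0$ for real $\eta$.

(b) There is an invariant sequence $U_I(\eta)$ supported in $\Lambda_{L_0}$, holomorphic in $|\eta|<\frac15$ and real for real $\eta$, such that
\[
\|U_I-(U^{\rm f})^{[\nu]}\|_{(2)}\le C\eps^{\nu+1},\qquad \|\cF(U_I)\|_{(2)}\le\exp(-L_0^{0.93}).
\]
\end{prop}

\begin{proof}
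Write $U=a_0\one_S+V$, where $V$ is invariant and vanishes on $S$. The equations become
\[
(U^3-U)_{e_1}=0,\qquad V_m=-\eps^2\mu(U^3-U)_m/p(Am)\quad(m\notin S).
\]
There are $33$ ways to write $e_1$ as an ordered sum of three elements of $S$. So the first equation reads $33a_0^3-a_0=O(V)$ and determines $a_0$ near $33^{-1/2}$ as an analytic function of $V$. The second is then solved recursively in powers of $\eps$. By induction, the lowest order term for $|m|_1=2i+1\ge3$ comes from the decompositions $m=m'+m''+m'''$ along which $|\cdot|_1$ is additive, and each of these contributes to $U^3$ with sign $(-1)^{i-1}$. This proves~(a).

For~(b), impose the second equation only for $m\in\Lambda_{L_0}\setminus S$, where $|p(Am)|\ge cL_0^{-4}$ by~\eqref{eq:dio}. The right-hand side is a contraction in $\|\cdot\|_{(3)}$ with constant $O(\eps^2L_0^4)$, and the truncated formal solution is a fixed point up to $O(\eps^{\nu+1})$. Finally, $\cF(U_I)$ vanishes on $\Lambda_{L_0}$ and is bounded in $\|\cdot\|_{(3)}$.
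\end{proof}

The linearisation at $U$ involves the \emph{potential} $W=3U^2-\delta_0$. For $k\in\C^3$ define
\[
(T(k)f)_m=p(k+Am)f_m+\eps^2\mu(Wf)_m .
\]
Then $d\cF_U=T(0)$, and translation by $m$ conjugates $T(k)$ to $T(k+Am)$. The formal potential is $W^{\rm f}=W^0+O(\eps^2)$, where the nonzero entries of $W^0$ are
\begin{equation}\label{eq:W0}
W^0_0=W^0_{2a}=\tfrac1{11},\qquad W^0_{a+b}=\tfrac2{11}\qquad(a,b\in S,\ b\neq\pm a).
\end{equation}
By Proposition~\ref{prop:approx}(a), $W^{\rm f}_m=0$ for odd $|m|_1$. For $|m|_1=2i\ge2$ and real $\eta$, the leading term of $\eps^2\mu W^{\rm f}_m$ is a positive multiple of $(-1)^{i-1}\eps^{2i}$. We call $W$ \emph{admissible} if it is even and $\|W-(W^{\rm f})^{[\nu]}\|_{(1)}\le\eps^\nu$.

\section{Counting lattice points}\label{sec:count}

In this section, we bound the number of points $\sigma+Am$, $m\in\Lambda_B$, in a thin subset of $\R^3$. The bounds are uniform in $\sigma\in\R^3$ and are trivial for bounded $B$, so we suppose that $B$ is large. A difference $v$ of two such points lies in $\Z[\tau]^3$ and satisfies $|v^*|\le CB$. The first result is Jarn\'{\i}k's argument~\cite{Jarnik}.

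\begin{lemma}\label{lem:J}
Let $\phi:(0,1)\to\R^3$ have $C^2$ norm at most $C$. The points $\sigma+Am$, $m\in\Lambda_B$, within distance $B^{-3}$ of the image of $\phi$ lie on $O(B^{2/3})$ lines.
\end{lemma}

\begin{proof}
Divide $(0,1)$ into intervals of length at most $h=cB^{-2/3}$. For three points near one of the resulting arcs, the cross product of their differences has size $O(h^3+B^{-3})$ and its conjugate has size $O(B^2)$. So it vanishes if $c$ is small.
\end{proof}

\begin{lemma}\label{lem:shell}
If $\delta\le B^{-12}$, then $\#\{m\in\Lambda_B:|\xi(\sigma+Am)|\le\delta\}\le CB^{2/3}$.
\end{lemma}

\begin{proof}
If the points are coplanar, they lie within $C\delta^{1/2}$ of a circle, possibly of radius zero. A line meets $\{|\xi|\le\delta\}$ in at most two intervals of length $O(\delta^{1/2})$, each containing at most one point by~\eqref{eq:dio}. Now apply Lemma~\ref{lem:J}.

Otherwise, choose four affinely independent points $\sigma'$ and $\sigma'+v_i$, $i=1,2,3$. Let $D=2\det(v_1,v_2,v_3)$, so $|D|\ge cB^{-3}$, and define $w$ by $2w\cdot v_i=|v_i|^2$. Then $Dw\in\Z[\tau]^3$ and $|\sigma'+w|\le CB^3\delta$. For any of the points $\sigma'+v$, the number $D^2(|v-w|^2-R)\in\Z[\tau]$ is $O(B^3\delta)$ with conjugate $O(B^8)$, so it is zero. Conjugating gives $|v^*-w^*|^2=R^*$. Hence $v$ and $v^*$ are both bounded, and the number of points is bounded by~\eqref{eq:gal}.
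\end{proof}

A \emph{test surface} is a real polynomial $Q$ on $\R^3$ of degree at most $r$, whose largest coefficient has modulus one, together with orthonormal coordinates $(t,z)\in\R^2\times\R$ such that
\[
\max_{|z|\le1}|Q(t,z)|\ge c_r\quad\text{for all $|t|\le6$.}
\]
If $c_r>0$ is small, then every such $Q$ admits such coordinates: choose a $z$-axis on which the top-degree part of $Q$ is nonzero and use compactness of the set of $Q$. Factorising $Q(t,\cdot)$ shows that, for real $|t|\le6$, complex $|z|\le6$ and small $\delta$,
\begin{equation}\label{eq:root}
|Q(t,z)|\le\delta\implies Q(t,\cdot)\text{ has a complex root within $C\delta^{1/r}$ of $z$.}
\end{equation}

\begin{prop}\label{prop:count}
There are absolute constants $r$ and $C$ with the following property. Let $\cB=\{k\in\R^3:|k|\le3,\,P(k)>0\}$, where $P$ is a polynomial of degree at most $D$ and $D\ge2$. Let $\delta\le B^{-C}$ and suppose that
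\begin{itemize}
\item[(a)] $\cB$ meets every line in a set of length at most $\delta$;
\item[(b)] for every test surface, the projection of $\cB\cap\{Q=0\}$ to the $t$-plane has area at most $\delta$.
\end{itemize}
Then $\#\{m\in\Lambda_B:\sigma+Am\in\cB\}\le D^CB^{3/4}$.
\end{prop}

\begin{proof}
Let $n=\binom{r+3}3$ and $s=\lfloor\sqrt{n/2}\rfloor$, and fix $r$ so large that $s>48r$.

{\it Step 1. Reduction to surfaces of degree $r$.}
By~(a), $\cB$ lies within $\delta$ of its boundary, which has dimension at most two. By~(A3) in the appendix, the boundary is covered by $D^C$ charts with bounded $C^s$ norm. Divide their domains into squares of side $h\approx B^{-1/24}$. This gives $D^CB^{1/12}$ patches.

Take $n$ of our points within $\delta$ of one patch and translate so that one of them is the origin. Evaluate the $n$ monomials of degree at most $r$ at these points. By Taylor's theorem, each monomial agrees on the patch, up to $O(h^s)$, with a polynomial of degree less than $s$ in two variables. So the resulting matrix is within $O(h^s+\delta)$ of a matrix of rank at most $s^2\le n/2$. Its determinant is therefore $O(B^{-sn/48})$. The determinant lies in $\Z[\tau]$ and has conjugate $O(B^{rn})$, so it vanishes. Hence all the points near the patch lie on one test surface $\{Q=0\}$.

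{\it Step 2. Reduction to curves.}
By~(b), the projection of $\cB\cap\{Q=0\}$ lies within $\delta^{1/2}$ of its own boundary $\Gamma$. By~\eqref{eq:root}, our points lie within $C\delta^{1/(2r)}$ of
\[
\{(t,\operatorname{Re}z):t\in\Gamma,\ z\in\C,\ |z|\le4,\ Q(t,z)=0\}.
\]
This set has dimension at most one, so by~(A3) it is covered by $D^C$ arcs with bounded $C^2$ norm. By Lemma~\ref{lem:J}, the points lie on $D^CB^{2/3}$ lines. Each line meets $\cB$ in $O(D)$ intervals of length at most $\delta$, and each interval contains at most one point. Since $\frac1{12}+\frac23=\frac34$, the result follows.
\end{proof}

\section{The linearised equation; resonant wavevectors}\label{sec:lin}

In this section, we show that $T(k)\ell=\delta_0$ has a good approximate solution unless $k$ lies in a very thin set. Subsection~\ref{sec:step} contains the passage between scales. Subsection~\ref{sec:trans} contains the transcendence result that starts the induction, and the induction is carried out in Subsection~\ref{sec:LDT}.

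\subsection{From one scale to the next}\label{sec:step}

Let $n\ge n_0$. A \emph{witness of scale $n$} for $k\in\C^3$ is a sequence $\ell$ supported in $\Lambda_n$ with
\[
\|\ell\|_{\ell^2}\le\exp(n^{0.9}),\qquad \|T(k)\ell-\delta_0\|_{\ell^2}\le2n^{-4}.
\]
We refer to the second norm as the \emph{residual}. We say that $k$ is \emph{$n$-good} if some $\ell$ supported in $\Lambda_n$ satisfies
\begin{equation}\label{eq:good}
\exp(-2n^{0.9})\|\ell\|_{\ell^2}^2+n^8\|T(k)\ell-\delta_0\|_{\ell^2}^2\le1 .
\end{equation}
We say that $k$ is \emph{$n$-bad} if it is not $n$-good and $|\operatorname{Re}k|\le3$. The set of real $n$-bad points is denoted $\cB_n$. The following properties are immediate for $|\operatorname{Im}k|\le1$, $|\eta|\le\frac15$ and bounded $W$.
\begin{itemize}
\item[(W1)] A sequence with support of bounded size about $0$, norm at most a fixed power of $1/\eps$, and residual at most $L_0^{-1}$, is a witness of scale $n_0$.
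\item[(W2)] If $|\xi(k)|\ge\rho$ with $\eps^{1/2}\le\rho\le1$, then $\delta_0/\xi(k)^2$ has residual $O(\eps^{1/2}+\rho'/\rho)$ at all points within $\rho'\le\rho$ of $k$. We call this the \emph{diagonal witness}.
\item[(W3)] If $k$ is not $n$-bad, then one sequence remains a witness of scale at most $n$ when $k$, $\eta$ and $W\in\ell^1$ are changed by $O(\exp(-n^{0.91}))$. It can be taken real if the data are real. (For $|\operatorname{Re}k|>3$, use~(W2).)
\end{itemize}

\begin{lemma}\label{lem:step}
Let $N\ge N_0$. Suppose that $k$, $\eta$ and $W$ depend holomorphically on $\zeta\in\Omega$, with $|k|\le C$, $|\eta|\le\frac15$ and $\|W\|_{(1)}\le C$. Consider only witnesses of scale at most $N^{0.02}$, and suppose that
\begin{itemize}
\item[(a)] for each $m\in\Lambda_N$ outside a set $\cS$ with $\#\cS\le N^{0.8}$, one sequence is a witness for $k+Am$ throughout $\Omega$;
\item[(b)] at each of the points $\zeta_1,\dots,\zeta_l\in\Omega$, where $1\le l\le r$, every $k+Am$ with $m\in\Lambda_N$ has a witness.
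\end{itemize}
Then there is a holomorphic function $F$ on $\Omega$ such that
\[
|F|\le\exp(N^{0.83}),\qquad \prod_i|F(\zeta_i)|\ge2^{-r^2},
\]
and $k$ is $N$-good wherever $|F|\ge\exp(-N^{0.89})$. In particular, $k$ is $N$-good at any point where the condition in~(b) holds.
\end{lemma}

\begin{proof}
Use the $\ell^1$ norm with weight $\exp(|m|^{0.95}/N^{0.02})$. Let $X$ be the space of sequences on $\Lambda_N$, and let $T'$ be $T(k)$ followed by restriction to $\Lambda_N$. Put $K=\exp(N^{0.02})$ and $M=\#\cS$. For $m\notin\cS$, let $\ell_m$ be the witness in~(a), translated to $m$.

Define $V:X\to X$ by $V\delta_m=T'\ell_m$ for $m\notin\cS$ and $V\delta_m=\delta_m$ for $m\in\cS$. By Lemma~\ref{lem:weight}, $\|V-\Id\|\le\frac12$. Hence every $f\in X$ can be written as
\[
f=T'Gf+Pf,\qquad Gf=\sum_{m\notin\cS}(V^{-1}f)_m\ell_m,\qquad Pf=(V^{-1}f)|_\cS .
\]
Here $G$ and $P$ are holomorphic in $\zeta$, with $\|G\|\le K$ and $\|P\|\le2$, and $P$ is the identity on $\C^\cS$. The same construction at $\zeta_i$ with $\cS$ empty gives a right inverse $G_i$ of $T'(\zeta_i)$ with $\|G_i\|\le K$.

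Let $Z_i(\zeta)=P(\zeta)T'(\zeta)G_i|_{\C^\cS}$. Then $Z_i(\zeta_i)=\Id$. Also $\|Z_i\|\le K^2$, since $\|T'\|\le CN^4$ on sequences supported in $\Lambda_{2N}$. So $F_i=\det Z_i$ satisfies $F_i(\zeta_i)=1$ and $|F_i|\le K^{2M}$. For each $i$, the polynomial $w\mapsto\sum_jw^jF_j(\zeta_i)$ has a coefficient equal to one, and so has Mahler measure at least $2^{-r}$. Since Mahler measure is multiplicative, we can choose $|w|=1$ so that $F=\sum w^jF_j$ has the two stated bounds.

If $|F(\zeta)|\ge\exp(-N^{0.89})$, then by Cramer's rule $\|Z_i^{-1}\|\le rMK^{2M}\exp(N^{0.89})$ for some $i$. Set $g=G_iZ_i^{-1}P\delta_0$, so that $P(\delta_0-T'g)=0$. Then $\ell=g+G(\delta_0-T'g)$ solves $T'\ell=\delta_0$ and has norm at most $\frac12\exp(N^{0.9})$. The weight exceeds $\exp(N^{0.93})$ outside $\Lambda_N$. So the restriction of $\ell$ to $\Lambda_N$ has residual $O(N^4\exp(N^{0.9}-N^{0.93}))$ and satisfies~\eqref{eq:good}. The last statement is the case where $\Omega$ is a point and $\cS$ is empty.
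\end{proof}

\subsection{Transcendence of the resonant surface}\label{sec:trans}

Let $\eta\in[0,\frac1{10}]$ and take $W=W^{\rm f}$. Solving $T(k)\ell=\Phi(k)\delta_0$ with $\ell_0=1$ in powers of $\eps$ gives
\begin{equation}\label{eq:Phi}
\Phi(k)=p(k)+\eps^2\mu W_0+\sum_{l\ge1}(-1)^l\!\!\sum_{m_1,\dots,m_l\neq0}\!\!\frac{(\eps^2\mu)^{l+1}W_{m_1}W_{m_2-m_1}\cdots W_{-m_l}}{p(k+Am_1)\cdots p(k+Am_l)} .
\end{equation}
The coefficients of $\eps^j$ in $\ell$ and $\Phi$ are rational in $k$. Their denominators are products of factors $\xi(k+Am)$ with $0<|m|_1\le j$. We write $\Phi_j$ for the coefficient in $\Phi$.

Let $\Sigma=\{\omega\in\C^3:\xi(\omega)=0\}$ and substitute $k=(1+\eps y)\omega$ with $\omega\in\Sigma$. Then
\[
\eps^{-2}\Phi=4y^2+4\eta y+(1-\eta^2)/11+O(\eps).
\]
The quadratic has distinct roots, so there are two formal solutions $y^\pm=\sum y^\pm_j(\omega)\eps^j$ of $\Phi=0$, with coefficients rational on $\Sigma$. Set $k^\pm(\omega)=(1+\eps y^\pm)\omega$.

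The next result says that a surface with infinitely many open gaps cannot be algebraic. The idea is familiar from periodic Fermi curves, see for example~\cite{KT}.

\begin{lemma}\label{lem:trans}
If $Q\in\C[[\eps]][k]$ is nonzero, then neither $Q(k^+)$ nor $Q(k^-)$ vanishes identically on $\Sigma$.
\end{lemma}

\begin{proof}
Fix a sign and omit it. For $j\ge2$, consider the smooth conic $\Gamma_j=\{\omega\in\Sigma:\omega\cdot k_1=-jR\}$. For $m\ne0$, the function $\xi(\omega+Am)=(2\omega\cdot Am+|Am|^2)/R$ vanishes identically on $\Gamma_j$ only if $m=2je_1$.

A path in~\eqref{eq:Phi} that visits $2je_1$ has order at least $\eps^{4j}$. Equality holds only if the path runs monotonically along the $e_1$-axis to $2je_1$ and monotonically back. The part of $\Phi_{4j}$ that is singular along $\Gamma_j$ is therefore $-b^2/\xi(k+2jk_1)^2$, where $b$ is the sum over the outward paths. On $\Gamma_j$, the intermediate denominators are $\xi(\omega+2ik_1)^2=16i^2(i-j)^2>0$. An outward path with steps $2i_1e_1,\dots,2i_le_1$ thus has sign
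\[
(-1)^{l-1}\prod_a(-1)^{i_a-1}=(-1)^{j-1}.
\]
This is independent of the path, so $b\neq0$ on $\Gamma_j$. Hence $\Phi_{4j}$ has a pole along $\Gamma_j$, while the earlier $\Phi_i$ are regular at its generic point. Now $(8y_0+4\eta)y_i+\Phi_{i+2}(\omega)$ is a polynomial in the earlier coefficients of $y$ and in derivatives of the earlier coefficients of $\Phi$. It follows that $y_{4j-2}$ has a pole along $\Gamma_j$.

Suppose that $Q(k^\pm)\equiv0$. We follow the proof of Eisenstein's theorem on algebraic power series. The polynomial $q(Y)=Q((1+\eps Y)\omega)$ is nonzero, and its coefficients are power series in $\eps$ over the ring of polynomial functions on $\Sigma$. Replacing $q$ by a derivative, we may suppose that $q(y)=0$ and $q'(y)=\eps^eh(\omega)+\cdots$ with $h\not\equiv0$. For $i>e$, the coefficient of $\eps^{i+e}$ in $q(y)=0$ expresses $hy_i$ as a polynomial in $\omega,y_0,\dots,y_{i-1}$. So the poles of all the $y_i$ lie on finitely many curves. This is a contradiction.
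\end{proof}

\begin{lemma}\label{lem:base}
There is a finite subset of $[0,\frac1{10}]$ such that, for every compact interval $I$ avoiding it, there exist $\nu$ and $c_1\in(0,\frac14)$ with the following property. Let $\eta\in I$, let $W$ be admissible, let $Q$ be a test surface and let $\sigma\in\R^3$. Then for all $t\in\R^2$ outside a set of area $C\eps^{c_1}$, the point $\sigma+(t,z)$ has a witness of scale $n_0$ whenever $z\in\C$, $Q(t,z)=0$ and $|(t,z)|\le5$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:trans}, the monomials of degree at most $r$ in $k^\pm(\omega)$ are linearly independent over $\C((\eps))$. So there are real points $\omega_i\in\Sigma$, avoiding all the denominators, at which the square matrix of their values has nonzero determinant for some $\eta$. The first coefficient of this determinant that is not identically zero in $\eta$ is analytic and has finitely many zeros in $[0,\frac1{10}]$. We remove these zeros for both signs. By Cramer's rule, there is then an integer $\nu_0$ such that, with $\nu=\nu_0+4$ and $\tilde k^\pm=(1+\eps(y^\pm)^{[\nu]})\omega$,
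\begin{equation}\label{eq:lower}
\max_i|Q(\tilde k^\pm(\omega_i)-\sigma)|\ge c\eps^{\nu_0}
\end{equation}
for all $\eta\in I$, all test surfaces and all $|\sigma|\le20$.

Let $k=\sigma+(t,z)$. By~(W2), we may suppose that $|\sigma|\le20$ and $|\xi(k)|<\eps^{1/2}$. Then $k=(1+\eps y)\omega$ with $|y|\le\eps^{-1/2}$ and $\omega\in\Sigma$ bounded. Put $\chi(\omega)=\prod_{0<|m|_1\le\nu+2}\xi(\omega+Am)$.

Suppose that $|\chi(\omega)|\ge\eps^{c'}$, where $c'>0$ is small depending on $\nu$. Then $T(k)\ell^{[\nu]}=\Phi^{[\nu]}(k)\delta_0+O(\eps^\nu)$ and $\Phi^{[\nu]}(\tilde k^\pm)=O(\eps^\nu)$. If $|\Phi^{[\nu]}(k)|\ge\eps^{\nu-1}$, then $\ell^{[\nu]}/\Phi^{[\nu]}(k)$ is a witness by~(W1). Otherwise, since the zeros in $y$ are simple, $|k-\tilde k^\pm(\omega)|\le C\eps^{\nu-2}$ for one of the signs. As $Q(k-\sigma)=0$, this gives $|Q(\tilde k^\pm(\omega)-\sigma)|\le C\eps^{\nu_0+2}$.

Consider the three polynomials $\chi$ and $\chi^C\,Q(\tilde k^\pm-\sigma)$ on $\Sigma$, where the power clears the denominators. They have bounded degree. Normalise each to have maximum modulus one on the real sphere. By~\eqref{eq:lower}, if $k$ has no witness then one of them, $P$ say, satisfies $|P(\omega)|\le C\eps^{c'}$.

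In the coordinates of the test surface, the product $P(t',z')P(t',-z')$ with $z'^2=R-t'\cdot t'$ is a polynomial in $t'$. It is nonzero since $\Sigma$ is irreducible, and its norm is bounded below by compactness. Since $|k-\omega|\le C\eps^{1/2}$, it is $O(\eps^{c'})$ at the real point $t'$ given by the first two coordinates of $k$. The result now follows from~(A1).
\end{proof}

\subsection{Large deviation estimates}\label{sec:LDT}

Let $\Omega_N\subset\C^3$ be the $\exp(-N^\theta)$-neighbourhood of the real ball $\{|k|\le4\}$.

\begin{thm}\label{thm:LDT}
Let $\eta\in I$, let $W$ be real and admissible, and let $N\ge N_0$.
\begin{itemize}
\item[(a)] $\cB_N$ meets every line in a set of length at most $\exp(-N^{0.05})$.
\item[(b)] Let $Q$ be a test surface and $\sigma\in\R^3$. The set of $t\in\R^2$ such that $\sigma+(t,z)$ is $N$-bad for some $(t,z)\in\Omega_N$ with $Q(t,z)=0$ has area at most $\exp(-N^{0.05})$.
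\item[(c)] If $N^\theta\ge N_0$, then $\#\{m\in\Lambda_N:\sigma+Am\in\cB_{N^\theta}\}\le N^{0.8}$ for all $\sigma\in\R^3$.
\end{itemize}
\end{thm}

\begin{proof}
By Cramer's rule, the minimum over $\ell$ of the left-hand side of~\eqref{eq:good} is a quotient of polynomials in $k\in\R^3$ of degree $O(n^6)$, with positive denominator. So by Proposition~\ref{prop:count}, parts~(a) and~(b) at scale $N^\theta$ bound the number in~(c) by $CN^{C\theta+3/4}$, with $C$ absolute. We fix $\theta\le10^{-4}$ so that this gives~(c).

We prove~(b) in two ranges simultaneously. In the \emph{initial range} $N\le N_0^{1/\theta}$, set $\rho=\eps^{c_1/(4r+4)}$. In the \emph{inductive range} $N>N_0^{1/\theta}$, set $\rho=\exp(-N^\theta)$ and assume~(a) and~(b) at scales $N^\theta$ and $N^{0.02}$. We may suppose that $|\sigma|\le10$.

Cover $\{|t|\le5\}$ by $O(\rho'^{-2})$ discs of radius $\rho'=\rho^{r+1}$, and let $t_0$ be the centre of one of them. By~\eqref{eq:root}, for complex $|t-t_0|<10\rho'$ every root of $Q(t,\cdot)$ of modulus at most $6$ is within $o(\rho)$ of a root of $Q(t_0,\cdot)$. So it suffices to consider the roots near each of the at most $r$ roots $z_0$ for which $(t_0,z_0)$ is within $2\rho$ of the real ball. Choose $\varrho\in\{\rho,3\rho,\dots,(2r+1)\rho\}$ so that the circle $|z-z_0|=\varrho$ is at distance at least $\rho$ from all roots of $Q(t_0,\cdot)$. Let
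\[
\Omega=\{|t-t_0|<10\rho'\}\times\{|z-z_0|<\varrho\}.
\]
The number $l$ of roots $z_1(t),\dots,z_l(t)$ inside the circle is independent of $t$, and $\Omega$ lies within $C\rho$ of a real point $k_0$. We apply Lemma~\ref{lem:step} with $k=\sigma+(t,z)$.

For hypothesis~(a) in the initial range, let $\cS$ consist of the $m$ with $|\xi(\sigma+k_0+Am)|\le\rho^{1/2}$, and use~(W2) and Lemma~\ref{lem:shell}. In the inductive range, let $\cS$ consist of the $m$ with $\sigma+k_0+Am\in\cB_{N^\theta}$, and use~(W3) and part~(c).

For hypothesis~(b), apply Lemma~\ref{lem:base}, or part~(b) at scale $N^{0.02}$, to the translates $\sigma+Am$ with $m\in\Lambda_N$. In the second case, note that $\Omega\subset\Omega_{N^{0.02}}$. The excluded values of $t$ have area $O(N^6\eps^{c_1})$ or $O(N^6\exp(-N^{0.001}))$ respectively, which is less than $\rho'^2$. So there is a real $t_1$ with $|t_1-t_0|\le\rho'$ for which we may take $\zeta_i=(t_1,z_i(t_1))$.

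The function $f(t)=\prod_iF(t,z_i(t))$ is holomorphic, with $|f|\le\exp(rN^{0.83})$ and $|f(t_1)|\ge2^{-r^2}$. If some $\sigma+(t,z_i(t))$ is $N$-bad, then $|f(t)|\le\exp(-\frac12N^{0.89})$. By~(A2), this happens on a subset of the disc of area at most $C\rho'^2\exp(-cN^{0.06})$. Summing over the roots $z_0$ and the discs gives~(b).

Part~(a) is the same argument with $t\in\R$ parametrising the line and no variable $z$. In the initial range, Lemma~\ref{lem:base} is replaced by the fact that $|\xi|\ge\eps^{1/2}$ outside a subset of the line of length $O(\eps^{1/4})$.
\end{proof}

\section{The linearised equation; phasons}\label{sec:ph}

Translations of the hull function produce six null vectors of $T(0)$. So wavevectors close to $AS$ are resonant for all values of $\eta$. In this section, we reduce $T(\sigma)$ for small $\sigma$ to a $12\times12$ matrix and bound its inverse by $C\eps^{-2}|\sigma|^{-2}$.

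Set $L_j=2^jL_0$, $\rho_0=2\eps^{1/20}$ and $\rho_j=\exp(-L_j^\theta)$ for $j\ge1$. Let $j(N)$ be the least $j\ge0$ with $L_j\ge3N$. Suppose that $|\eta|<\frac15$, that $W$ is admissible, and that $\|W\|_{(s)}\le C$ for some $s\in[1,2]$. We say that $W$ is \emph{nonresonant up to level $j$} if, whenever $1\le i\le j$ and $L_{i-1}<|m|\le L_i$, one sequence is a witness of scale at most $|m|^\theta$ for all points $\sigma+Am$ with $|\sigma|\le\rho_i$. For $m\in\Lambda_{L_0}\setminus S$, the diagonal witness serves for all $|\sigma|\le\rho_0$, by~\eqref{eq:dio}.

Assume nonresonance up to level $j$, and let $i\le j$ and $|\sigma|\le\rho_i$. Let $\Pi_i$ denote restriction to $\Lambda_{L_i}\setminus S$. The translated witnesses $\ell_m$ vanish on $S$ and satisfy $\|T(\sigma)\ell_m-\delta_m\|_{(s)}\le\frac12\|\delta_m\|_{(s)}$. This is clear for $|m|\le L_0$ and follows from Lemma~\ref{lem:weight} otherwise. A Neumann series now gives an operator $G_i(\sigma)$ with values supported in $\Lambda_{2L_i}\setminus S$ such that
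\begin{equation}\label{eq:G}
\Pi_iT(\sigma)G_i(\sigma)=\Id,\qquad \|G_i\|_{(s)}\le\exp(L_i^\theta),\qquad\|G_0\|_{(s)}\le CL_0^4 .
\end{equation}
For $a\in S$, let $E^i_a=\delta_a-G_i\Pi_iT\delta_a$. Then
\begin{equation}\label{eq:M}
T(\sigma)E^i_a=\sum_{b\in S}\cM_i(\sigma)_{ba}\,\delta_b+r^i_a,
\end{equation}
where $r^i_a$ is supported outside $\Lambda_{L_i}$. In particular, $\|r^i_a\|_{\ell^1}\le\exp(-L_i^{0.94})$. Everything is holomorphic in $\sigma$, and also in $\eta$ if $W$ is holomorphic and the witnesses are kept fixed. Let $W^0_S=(W^0_{a-b})_{a,b\in S}$ and let $\mathcal J$ be the reflection $m\mapsto-m$.

\begin{lemma}\label{lem:red}
We have $\cM_j(\sigma)=\diag\big(p(\sigma+Aa)\big)+\eps^2(1-\eta^2)W^0_S+\eps^2\cE(\sigma)$, where $\cE$ has $C^2$ norm $O(\eps)$ on $|\sigma|\le\rho_j/2$. Moreover, on $|\sigma|\le\rho_j$ the matrices $\cM_j(\sigma)$, $\cM_j(\sigma)^T$ and $\mathcal J\cM_j(-\sigma)\mathcal J$ agree up to $O(\exp(-L_j^{0.92}))$.
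\end{lemma}

\begin{proof}
The matrix $T(\sigma)$ is symmetric. So if $T(\sigma)\psi=f+f'$ with $f$ supported on $S$, then pairing with $E^i_a$ bilinearly gives
\begin{equation}\label{eq:pair}
(\cM_i^T\psi|_S)_a=f_a+\langle E^i_a,f'\rangle-\langle r^i_a,\psi\rangle .
\end{equation}
Taking $\psi=E^i_b(\sigma)$ and $\psi=\mathcal JE^i_b(-\sigma)$ gives the second statement, at every level $i\le j$. Taking $\psi=E^{i-1}_b$ gives $\cM_i-\cM_{i-1}=O(\exp(-L_{i-1}^{0.92}))$ on $|\sigma|\le\rho_i$. By Cauchy's estimates, these differences contribute less than $\eps$ in total to the $C^2$ norm of $\cE$. At level $0$, it follows from~\eqref{eq:G} that $\cE=(\mu-1+\eta^2)W^0_S+O(\eps^2L_0^4)$ on $|\sigma|\le\rho_0$. Cauchy's estimates again give the result.
\end{proof}

Now let $\eta\in I$ and let $\sigma\neq0$ be real. Write
\[
\eps^{-1}\xi(\sigma\pm k_i)=Y\pm X_i,\qquad Y=\frac{|\sigma|^2}{R\eps},\qquad X_i=\frac{2\sigma\cdot k_i}{R\eps}.
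\]
Split $\C^S$ into even and odd vectors. By~\eqref{eq:W0}, $W^0_S$ vanishes on the odd vectors. On the even vectors it acts as $\Theta=(4\,\one\one^T-2\Id)/11$, where $\one=(1,\dots,1)^T\in\R^6$. Hence
\begin{equation}\label{eq:block}
\eps^{-2}\cM_j-\cE=\begin{pmatrix}\alpha+(1-\eta^2)\Theta&\beta\\ \beta&\alpha\end{pmatrix},
\end{equation}
where $\alpha$ and $\beta$ are diagonal with entries $\alpha_i=X_i^2+Y^2+2\eta Y>0$ and $\beta_i=2X_i(Y+\eta)$. The Schur complement of the lower right block is
\[
\cG=\diag(g_i)+(1-\eta^2)\Theta,\qquad g_i=\alpha_i-\beta_i^2/\alpha_i .
\]

\begin{lemma}\label{lem:cG}
There is a constant $C$ such that (a) if $|\sigma|\le\eps^2$, then $\|\cG^{-1}\|\le C$ for all $\eta\in I$; and (b) for every $\sigma$, we have $\|\cG^{-1}\|\le C$ for some $\eta\in I$.
\end{lemma}

\begin{proof}
(a) Here $\alpha_i=o(1)$ and $\beta_i^2/\alpha_i\le4(Y+\eta)^2$, so $|g_i|\le0.05$. The eigenvalues of $\Theta$ are $2$ and $-2/11$, and the bound follows.

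(b) If this fails, there is a sequence $(X,Y)\in\R^6\times(0,\infty)$ along which $\|\cG^{-1}\|\to\infty$ for every $\eta\in I$. Note that $g_i$ is the harmonic mean of the two numbers $x^2+2\eta x$ with $x=Y\pm X_i$. Pass to a subsequence along which all the quantities below have limits. If both values of $x$ are unbounded, then $g_i\to\infty$. If exactly one is unbounded, then the limit of $g_i$ is affine in $\eta$. If neither is unbounded, write
\[
g_i=\frac{Y^2-X_i^2}{X_i^2+Y^2+2\eta Y}\,\big((Y+2\eta)^2-X_i^2\big).
\]
If $Y/(X_i^2+Y^2)\to0$, then the limit is a constant minus $4\eta^2$. Otherwise, dividing the numerator and denominator by $Y$ shows that the limit is a rational function which is $O(\eta)$ at infinity.

Restrict to the $n$ indices with finite limits. The determinant of the limiting matrix is rational in $\eta$ and asymptotic to $\eta^{2n}\det(-\Theta'-4P)$ as $\eta\to\infty$. Here $\Theta'$ is a principal submatrix of $\Theta$ and $P$ is a coordinate projection. Since $\frac{11}2(\Theta'+4P)\equiv\Id\bmod2$, this determinant is nonzero at some $\eta\in I$. For this $\eta$, the matrices $\cG^{-1}$ stay bounded, which is a contradiction.
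\end{proof}

\begin{prop}\label{prop:ph}
Let $N\ge N_0$, $j=j(N)$ and $\eta\in I$. Suppose that $U$ is invariant with
\[
\|U-33^{-1/2}\one_S\|_{(1)}\le C\eps^2,\qquad \|\cF(U)\|_{(1)}\le\exp(-L_j^{0.93}),
\]
and that its potential is nonresonant up to level $j$. If $\exp(-N^{0.01})\le|\sigma|\le\rho_j/2$ and $\|\cG^{-1}\|\le C$, then every $\sigma+Aa$ with $a\in S$ has a witness of scale $N^{0.02}$.
\end{prop}

\begin{proof}
For $1\le i\le6$, the sequence $\psi=(m_iU_m)$ satisfies $(T(0)\psi)_m=m_i\cF(U)_m$. The restrictions of these six sequences to $S$ form a basis of the odd vectors. So by~\eqref{eq:pair} and Lemma~\ref{lem:red}, the odd-odd and off-diagonal blocks of $\cE(0)$ are $O(\exp(-L_j^{0.9}))$. The same bound holds for the gradient at $0$ of the odd-odd block, by the reflection symmetry and Cauchy's estimates. Let $D$ equal $1$ on even vectors and $|\sigma|$ on odd vectors. By Taylor's theorem, $\|D^{-1}\cE(\sigma)D^{-1}\|\le C\eps$.

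We have $\alpha_i\ge c|\sigma|^2$ and $|\beta_i|/\alpha_i\le1+\alpha_i^{-1/2}\le C/|\sigma|$. By the block inversion formula, the matrix $\cM'$ in~\eqref{eq:block} satisfies $\|D\cM'^{-1}D\|\le C$. Hence $\|\cM_j(\sigma)^{-1}\|\le C\eps^{-2}|\sigma|^{-2}$.

Put $\ell=\sum_b(\cM_j^{-1})_{ba}E^j_b$. If $j=0$, then $\|E^j_b\|_{(1)}\le C$, and otherwise $L_j<6N$. In both cases $\|\ell\|_{(1)}\le\exp(3N^{0.01})$. By~\eqref{eq:M}, $T(\sigma)\ell-\delta_a=O(\exp(-L_j^{0.9}))$. With $n=N^{0.02}$, restricting $\ell$ to $\Lambda_{n/2}$ changes the residual by $O(L_j^4\exp(3N^{0.01}-(n/2)^{0.95}))$. Translating by $-a$ gives the witness.
\end{proof}

\section{Existence of steady states}\label{sec:exist}

In Subsection~\ref{sec:newton}, we run the Newton scheme on nested families of intervals of $\eta$. In Subsection~\ref{sec:meas}, we show that most values of $\eta$ survive.

\subsection{The Newton scheme}\label{sec:newton}

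For an interval $J$, let $D_J$ be the complex disc with the same centre and radius $10|J|$. Let $s_j=1+1/(j+1)$. We construct \emph{generations} of closed intervals $J$. Each carries a finitely supported invariant sequence $U_J(\eta)$, holomorphic on $D_J$ and real for real $\eta$, with potential $W_J$. If $J$ has generation $j$ and parent $J^-$, then on $D_J$
\begin{equation}\label{eq:ind}
\|\cF(U_J)\|_{(s_j)}\le\exp(-L_j^{0.93}),\qquad \|U_J-U_{J^-}\|_{(s_{j-1})}\le\exp(-L_{j-1}^{0.92}).
\end{equation}
Generation $0$ consists of $I$, with $U_I$ as in Proposition~\ref{prop:approx}.

By~\eqref{eq:ind}, all the $W_J$ are admissible and $\|W_J\|_{(s_j)}\le C$. Suppose that $J'$ has generation $j(n)$, where $n\ge N_0$, and that $J$ equals or descends from $J'$. Then~\eqref{eq:ind} and Cauchy's estimate on $D_{J'}$ give
\begin{equation}\label{eq:comp}
\|W_J(\eta)-W_{J'}(\eta')\|_{\ell^1}\le\exp(-n^{0.91})
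\end{equation}
for $\eta\in D_J$ and $\eta'\in J'$ with $|\eta-\eta'|\le Ce^{-n}$.

To form generation $j\ge1$, divide each interval of generation $j-1$ into equal closed intervals of length between $\rho_j/20$ and $\rho_j/10$. We retain $J$ if it contains a point $\eta_J$ with the following property:
\begin{quote}
whenever $L_{j-1}<|m|\le L_j$, the point $Am$ is not $|m|^\theta$-bad for $W_{J'}(\eta_J)$, where $J'$ is the ancestor of $J$ of generation $j(|m|^\theta)<j$.
\end{quote}

\begin{prop}\label{prop:newton}
For each retained $J$ of generation $j$, there exists $U_J$ as above. Moreover, $W_J(\eta)$ is nonresonant up to level $j$ for all $\eta\in D_J$.
\end{prop}

\begin{proof}
Let $U=U_{J^-}$. By~\eqref{eq:comp} and~(W3), applied to $J$ and its ancestors, the potential of $U$ is nonresonant up to level $j$ on $D_J$, with real witnesses independent of $\eta$. The same argument applies to $W_J$ once~\eqref{eq:ind} is proved.

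Take $\sigma=0$ and $s=s_{j-1}$ in Section~\ref{sec:ph}. Let $h_1$ and $E$ be the averages over $H$ of $-G_j\Pi_j\cF(U)$ and $\sum_aE^j_a$. Since $T(0)$ commutes with $H$, we have on $\Lambda_{L_j}$
\[
\cF(U)+T(0)h_1=b_1\one_S,\qquad T(0)E=b_2\one_S
\]
for scalars $b_1,b_2$. By Lemma~\ref{lem:red}, $b_2=\eps^2(2(1-\eta^2)+O(\eps))$. Define $h=h_1-b_1E/b_2$ and $U_J=U+h$.

Write $\varpi=\|\cF(U)\|_{(s)}$ and $K=\exp(3L_j^\theta)$. By~\eqref{eq:G}, $\|h\|_{(s)}+\|T(0)h\|_{(s)}\le K\varpi$, which gives the second estimate in~\eqref{eq:ind}. Next,
\[
\cF(U_J)=\big(\cF(U)+T(0)h\big)+\eps^2\mu(3Uh^2+h^3),
\]
and the first term vanishes on $\Lambda_{L_j}$. Hence
\[
\|\cF(U_J)\|_{(s_j)}\le CK^2\varpi\Big(\exp\Big(-\frac{L_j^{0.95}}{j(j+1)}\Big)+\varpi\Big).
\]
Since $2L_{j-1}^{0.93}=2^{0.07}L_j^{0.93}$, this is at most $\exp(-L_j^{0.93})$.
\end{proof}

\subsection{Variation of the wavenumber}\label{sec:meas}

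We first deal with the initial range of scales, away from the phasons.

\begin{lemma}\label{lem:cluster}
Let $N_0\le N\le L_0$ and $k\in\R^3$, and suppose that $\dist(k,A\Lambda_{2N})>\eps^{1/20}$. Then there exists $\eta\in I$ such that, for the potential $W_I(\eta)$, every $k+Am$ with $m\in\Lambda_N$ has a witness of scale $n_0$.
\end{lemma}

\begin{proof}
By~(W2), we need only consider sites with $|\xi(k+Am)|\le\eps^{1/5}$. Join two such sites if their difference lies in the support of $W^0$. A connected set of $n$ sites lies in a ball of radius $2n$. So for any fixed $n$, Lemma~\ref{lem:shell} gives $n\le Cn^{2/3}$ once $\eps$ is small. Hence the connected components have bounded size.

Let $\Gamma$ be a component meeting $\Lambda_N$. It contains no pair $m\pm a$ with $a\in S$. Otherwise, adding the two values of $\xi$ would give $|k+Am|\le C\eps^{1/10}$, contrary to the hypothesis. By~\eqref{eq:W0}, it follows that $11W^0_\Gamma\equiv\Id\bmod2$, where $W^0_\Gamma=(W^0_{m-m'})_{m,m'\in\Gamma}$. So all principal minors of $W^0_\Gamma$ are nonzero.

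Put $x_m=\xi(k+Am)/\eps$ and
\[
\cM_\Gamma=\diag(x_m^2+2\eta x_m)+(1-\eta^2)W^0_\Gamma .
\]
The matrix $\diag(1+x_m^2)^{-1}\cM_\Gamma$ extends continuously to $x_m\in\R\cup\{\infty\}$, with a row of the identity where $x_m=\infty$. Its determinant is a polynomial in $\eta$. The leading coefficient is a nonzero multiple of the minor of $W^0_\Gamma$ on the indices with $x_m$ finite, so the polynomial is never identically zero. By compactness and~(A1), $\|\cM_\Gamma^{-1}\|\le C\eps^{-1/2}$ outside a set of $\eta$ of measure $C\eps^c$, with $c$ absolute. There are $O(L_0^6)$ components, so for small $c_0$ some $\eta\in I$ serves for all of them.

For $m\in\Gamma$, let $\ell=\eps^{-2}\cM_\Gamma^{-1}\delta_m$. Then $T(k)\ell=\delta_m+v+O(\eps^{1/2})$, where $v=O(\eps^{-1/2})$ is supported on neighbours of $\Gamma$. There $|p|\ge\frac12\eps^{2/5}$. So $\ell-v/p$ has residual $O(\eps^{1/2})$, and~(W1) applies.
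\end{proof}

\begin{prop}\label{prop:eta}
Let $N\ge N_0$ and let $J$ have generation $j(N)$. Suppose that $k\in\R^3$ satisfies $\dist(k,A\Lambda_{2N})\ge\exp(-N^{0.01})$. Then the set of $\eta\in J$ for which $k$ is $N$-bad for $W_J(\eta)$ has measure at most $|J|\exp(-N^{0.05})$.
\end{prop}

\begin{proof}
We may suppose that $|k|\le3$. Write $k=\sigma+Am_0$ with $m_0\in\Lambda_{2N}$ and $|\sigma|$ minimal. The points $k+Am$ with $m\in\Lambda_N$ then have the form $\sigma+Am'$ with $|m'|\le3N\le L_{j(N)}$.

It suffices to verify the hypotheses of Lemma~\ref{lem:step} with $\Omega=D_J$ and one point $\zeta_1\in J$. For then~(A2) bounds the measure by $C|J|\exp(-cN^{0.06})$.

{\it Case 1. $N\le N_0^{1/\theta}$, so that $J=I$.}
Let $\cS$ consist of the $m$ with $|\xi(k+Am)|\le\eps^{1/5}$. Hypothesis~(a) follows from~(W2) and Lemma~\ref{lem:shell}. If $|\sigma|>\eps^{1/20}$, then hypothesis~(b) is Lemma~\ref{lem:cluster}. If $|\sigma|\le\eps^{1/20}$, choose $\zeta_1$ by Lemma~\ref{lem:cG}(b). The sites $m'\notin S$ have diagonal witnesses, and the sites in $S$ have witnesses by Proposition~\ref{prop:ph}.

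In the remaining cases, $N>N_0^{1/\theta}$. We write $n=N^{0.02}$ and assume the result at scale $n$.

{\it Case 2. $|\sigma|<\exp(-n^{0.01})$.}
Since $\theta\le10^{-4}$, we have $|\sigma|\le\min\{\rho_{j(N)}/2,\eps^2\}$. Let $\eta\in J$ be arbitrary. The sites $m'\notin S$ have witnesses of scale at most $n$, by nonresonance. The sites in $S$ have witnesses by Lemma~\ref{lem:cG}(a) and Proposition~\ref{prop:ph}. By the last statement of Lemma~\ref{lem:step}, $k$ is $N$-good, so the set in question is empty.

{\it Case 3. $|\sigma|\ge\exp(-n^{0.01})$.}
Apply Theorem~\ref{thm:LDT}(c) to $W_{J'}(\eta_J)$, where $J'$ is the ancestor of generation $j(N^\theta)$. Since $|J|\le\exp(-N^\theta)$, hypothesis~(a) follows from~\eqref{eq:comp} and~(W3).

Each $k+Am$ with $m\in\Lambda_N$ satisfies the assumption of the proposition at scale $n$. Apply the result at this scale to the ancestor of generation $j(n)$. The values of $\eta$ for which one of these points is $n$-bad have measure $O(N^6\exp(-N^{0.001}))$. This is less than $|J|$, because $|J|\ge\frac1{20}\exp(-(6N)^\theta)$. So some $\zeta_1\in J$ avoids them, and hypothesis~(b) follows from~\eqref{eq:comp} and~(W3).
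\end{proof}

\begin{pfof}{Theorem~\ref{thm:main}}
Let $|m|>L_0$ and $N=|m|^\theta$. By~\eqref{eq:dio}, $\dist(Am,A\Lambda_{2N})\ge c/|m|$, so Proposition~\ref{prop:eta} applies to $k=Am$. An interval is discarded only if each of its points makes one of the relevant $Am$ bad. Summing over $m$ and over the intervals of generation $j(|m|^\theta)$, the discarded intervals have total measure at most
\[
|I|\sum_{|m|>L_0}\exp(-|m|^{0.05\theta}),
\]
which tends to zero with $\eps$.

Any other $\eta\in I$ lies in a nested sequence of intervals $J$, one from each generation. By~\eqref{eq:ind}, the sequences $U_J(\eta)$ converge in $\|\cdot\|_{(1)}$ to a real invariant solution $U$ of $\cF(U)=0$. The amplitudes decay faster than any power of $|m|$, so~\eqref{eq:u} is a smooth steady state. By Proposition~\ref{prop:approx}, $U=(U^{\rm f})^{[2]}+O(\eps^3)$. This gives the stated estimate on $U$, with a constant independent of $I$ once $\eps$ is small enough.

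A single interval $I$ yields a set $E_\lambda$ of positive measure for every small $\lambda$. By Lemma~\ref{lem:base}, finitely many such intervals cover $(0,\frac1{10})$ up to a set of arbitrarily small measure. Using more intervals as $\lambda\to0$ gives the last statement.
\end{pfof}

\appendix

\section{Standard estimates}\label{app}

We use the following three results.
\begin{itemize}
\item[(A1)] \emph{Remez's inequality}~\cite{BG}. Let $P$ be a polynomial on $\R^l$ of degree at most $D$ with a coefficient of modulus at least one. In a fixed ball, the set $\{|P|\le\delta\}$ has measure at most $C\delta^{1/D}$, where $C$ depends only on $l$, $D$ and the ball.

\item[(A2)] \emph{Cartan's estimate}~\cite[Lecture~11]{Levin}. Let $l\in\{1,2\}$, $t_0\in\R^l$ and $K\ge1$. Suppose that $f$ is holomorphic with $|f|\le e^K$ on the complex ball $|t-t_0|<10\rho$, and that $|f(t_1)|\ge e^{-K}$ at a real point with $|t_1-t_0|\le\rho$. Then the real points with $|t-t_0|\le\rho$ and $|f(t)|\le e^{-Y}$ have measure at most $C\rho^le^{-cY/K}$, where $c$ and $C$ are absolute. (The case $l=2$ follows from the case $l=1$ using polar coordinates about $t_1$.)

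\item[(A3)] \emph{Semialgebraic sets.} The complexity of a semialgebraic set is the sum of the degrees of the polynomials defining it. In a fixed number of variables, boundaries and projections of sets of complexity $D\ge2$ have complexity at most $D^C$~\cite[Chapter~14]{BPR}. Fix $s\ge1$. By the Yomdin-Gromov lemma in the form of~\cite[Theorem~1]{BN}, a subset of a unit cube of dimension $l$ and complexity $D$ is covered by the images of $D^C$ maps defined on $(0,1)^l$ with $C^s$ norm at most $C$. Here $C$ depends only on $s$ and the number of variables.
\end{itemize}

Finally, we give the weighted estimate for witnesses used in Sections~\ref{sec:lin} and~\ref{sec:ph}.

\begin{lemma}\label{lem:weight}
Let $\ell_m$ be a witness of scale $n$ for $k+Am$, translated to $m$. Use the $\ell^1$ norm with weight $e^w$, where either
\begin{itemize}
\item[(a)] $w=|\cdot|^{0.95}/n'$ with $n'\ge n$, and $\|W\|_{(1)}\le C$; or
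\item[(b)] $w=s|\cdot|^{0.95}$ with $s\in[1,2]$ and $n\le|m|^\theta$, and $\|W\|_{(s)}\le C$.
\end{itemize}
Then $\|\ell_m\|\le Cn^3\exp(n^{0.9})\|\delta_m\|$ and $\|T(k)\ell_m-\delta_m\|\le\frac12\|\delta_m\|$.
\end{lemma}

\begin{proof}
In both cases, $w\le w(m)+C$ on $m+\Lambda_{2n}$. By Cauchy-Schwarz, this gives the first estimate. It also shows that this ball contributes at most $Cn^{-1}\|\delta_m\|$ to the second.

Outside the ball, $T(k)\ell_m$ is a sum of terms $\eps^2\mu W_i(\ell_m)_{m+i'}$ located at $m+i+i'$, where $|i'|\le n\le|i|$. Take $s=1$ in case~(a). We claim that
\[
w(m+i+i')-w(m)\le C+s|i|^{0.95}-n^{0.95}/20 .
\]
In case~(a), this follows from subadditivity. In case~(b), apply the inequality $(x+y)^{0.95}\le x^{0.95}+y^{0.95}-\frac1{20}\min\{x,y\}^{0.95}$ with $x=|m|+n$ and $y=|i|$. So these terms contribute at most $Cn^3\exp(n^{0.9}-n^{0.95}/20)\|\delta_m\|$. The result follows since $n\ge n_0$ is large.
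\end{proof}

\end{document}
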